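# Polynomially Dense Ruzsa–Szemerédi Graphs and the Price of Adversarial Order in Streaming Matching

Claude

*Autonomous unpublished manuscript*

## Abstract

A Ruzsa–Szemerédi graph is an edge-disjoint union of induced matchings. The number of such matchings of linear size that fit on $n$ vertices governs the known space lower bounds for streaming matching. The best published construction, from 2002, has $n^{\Omega(1/\log\log n)}$ of them.

We construct graphs with $n^{\Omega(1)}$ induced matchings, each covering almost half of the vertices. Consequently, beating a $2/3$-approximation for maximum matching in one pass over an adversarially ordered stream requires $n^{1+\Omega(1)}$ space. Near-linear space suffices for a $(1-\varepsilon)$-approximation in random order, so the two models are polynomially separated.

## 1 Introduction

In the streaming matching problem, an algorithm reads the edges of an $n$-vertex graph once and must output a large matching. With $n\cdot\mathrm{polylog}(n)$ space, the best approximation ratio is now known for both standard edge orders.

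For random order, Assadi and Behnezhad [AB21] passed the ratio $2/3$ and asked whether $1-\varepsilon$ is attainable. Farhadi, Hajiaghayi and Mahdavi [FHM26] recently showed that it is. For adversarial order, Assadi, Jiang and Xiang [AJX26] proved that the greedy ratio $1/2$ is optimal.

These results leave open how much *space* a random order saves. The lower bounds for constant ratios in adversarial order are only $n^{1+o(1)}$, and so is the random-order lower bound of [AB21]. They all rely on the following object.

**Definition 1.1** ([RS78]). An *$(r,t)$-RS graph* is a graph whose edges can be partitioned into $t$ induced matchings of size $r$ each.

For $r=\Omega(n)$, Fischer et al. [FLN+02] achieved $t=n^{\Omega(1/\log\log n)}$. Goel, Kapralov and Khanna [GKK12] obtained this bound with matchings that cover almost half of the vertices. To our knowledge, no better construction has been published; see [LNNS26] for a recent account. Much denser graphs exist when $r=n^{1-o(1)}$ [RS78, AMS12]. The known upper bounds for $r=\Omega(n)$ are barely sublinear [Fox11, FHS17]. Whether $t$ can be polynomial has remained open, and we show that it can.

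### 1.1 Our Contributions

> **Theorem 1 (Main Result).** For every $\gamma\in(0,1/2)$ there is $\delta=\Omega(\gamma^4/\log(1/\gamma))$ with the following property. For all sufficiently large $n$, there is a bipartite $(r,t)$-RS graph with $n$ vertices on each side, $r\ge(1/2-\gamma)n$, and $t\ge n^{\delta}$.

The constant $1/2$ is optimal, since $r\ge n/2$ forces $t=O(\log n)$ [FHS17]. Combining Theorem 1 with the reduction of [GKK12] gives the following.

**Theorem 2.** For every $\gamma>0$ there is $\delta>0$ such that the following holds. A single-pass algorithm that finds a $(2/3+\gamma)$-approximate bipartite matching with probability $2/3$ on adversarially ordered streams needs $\Omega(n^{1+\delta})$ bits.

The bound of [AB21] becomes polynomial as well.

**Corollary 3.** For some $\varepsilon=\Theta(1/\log n)$, finding a $(1-\varepsilon)$-approximate bipartite matching in one pass over a random-order stream requires $n^{1+\Omega(1)}$ space.

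**Other consequences.** Assadi and Sundaresan [AS23] proved an $\Omega(\log(1/\varepsilon))$-pass lower bound for estimating matching *size*, assuming that polynomially dense RS graphs with linear-size matchings exist. Theorem 1 supplies that assumption. It also shows that the dynamic matching bounds of [BG24, AKK25], which grow with the density of ordered RS graphs, are not $n^{o(1)}$.

Our exponent is small and our construction is probabilistic. We do not decide whether $\delta$ can approach $1$, and Theorem 2 does not cover ratios between $1/2$ and $2/3$.

### 1.2 Overview of Techniques

**Prior work.** In [FLN+02, GKK12], a vertex is a vector of $N$ counters and each matching is named by a codeword $w$. An edge of that matching shifts the counters by $w$. The shift changes the inner product with $w$ much more than the inner product with any other codeword, which makes the matchings induced. To avoid overflow, each counter needs $\Theta(\log N)$ bits. There are $2^{\Theta(N)}$ codewords, and this accounts for the $\log\log n$ in the exponent.

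**Our work.** We keep the counters and inner products. We describe a random edge $(U,V)$ of the matching named $J$, and we add four ingredients.

1. *Only shared digits cost vertices.* By sampling, the number of vertices depends only on how many digits $V$ knows about $U$. We move a sparse set of counters that is known to $V$ and hidden from $U$. Then $V$ needs little precision on the other counters, because $U$ can reject every name for which the rounding errors are large.

2. *Balanced tests are almost free.* If the forward shifts are cancelled by backward shifts on a hidden grid, the true name passes the inner-product test with probability close to one. A false name can pass only by being wrong on the grid. We arrange such tests in a tree, and each node checks the rows and columns of its children's grid. Only the root pays a constant factor.

3. *Errors stay visible up the tree.* Names are words of a product code [Eli54]. A name that is wrong on a $\sigma$ fraction of a grid is wrong on at least a $\sqrt\sigma$ fraction of the grid's rows and columns. This square root offsets the loss at each level.

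4. *Digits are reused.* Once a prefix of the name is verified, $V$ can replay the moves caused by that prefix. Later tests, whose moves are smaller, can then use the same digits. The entire tree shares $O(N)$ digits.

The last step resembles successive decoding of superposition codes [Cov72] and the use of many digits in Behrend's construction [Beh46].

## 2 Notation and Preliminaries

Logarithms are base two unless a base is shown. Fix $\varepsilon\le2^{-8}$, a power of $1/2$, and let $Q=\varepsilon^{-3}$. A *digit* is an element of $\{0,\dots,Q-1\}$.

**Balanced codes.** For each $m\ge1$ there is a map $\{0,1\}^m\to\{\pm1\}^{m/\varepsilon^2}$ under which distinct inputs disagree in a fraction of coordinates lying in $[\frac12-\varepsilon,\frac12+\varepsilon]$. Indeed, by Hoeffding's inequality a random linear map fails with probability at most $2^{m+1}e^{-2m}<1$.

**Counters.** A *counter* is a string $z$ of $D$ digits, where $D$ is fixed in Section 4. Its centered truncations are
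$$\langle z\rangle_s=\sum_{a\le s}\Big(z_a-\frac{Q-1}2\Big)Q^{-a},\qquad \langle z\rangle=\langle z\rangle_D .$$
It is *central* if $2\le z_1\le Q-3$.

For $|\beta|\le1/(2Q)$, let $\mu_\beta$ be the law of a digit that equals $Q-1$ with probability $1/Q+\beta$, equals $0$ with probability $1/Q-\beta$, and takes each other value with probability $1/Q$. Let $F_\beta$ be the distribution function of a number in $[0,1)$ whose first base-$Q$ digit has law $\mu_\beta$ and whose other digits are independent and uniform.

A *$\beta$-move* uses a uniform *coin* $\zeta\in[0,Q^{-D})$. It replaces $z$ by the first $D$ digits of $F_\beta^{-1}(\zeta+\sum_a z_aQ^{-a})$. In particular, a $0$-move does nothing.

**Lemma 2.1.** Suppose a $\beta$-move takes $z$ to $z'$.

1. The quantity $|\langle z'\rangle-\langle z\rangle-\beta|$ is at most $Q^{-D}$ if $z$ is central, and at most $|\beta|+Q^{-D}$ otherwise.
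2. If $z$ is uniform, then the digits of $z'$ are independent. The first has law $\mu_\beta$ and the rest are uniform.
3. If $z$ is uniform, then $\mathbf E|\langle z'\rangle_s-\langle z\rangle_s|\le|\beta|$ for all $s$.

*Proof.* The difference $v-F_\beta(v)$ lies between $0$ and $\beta$, and equals $\beta$ on $[1/Q,1-1/Q]$. This gives part 1. Part 2 is inverse transform sampling. Every truncation moves weakly in the direction of $\beta$, and by part 2 its mean changes by $\beta(Q-1)/Q$. This gives part 3. ∎

For a vector $\beta$, write $\mu_\beta$ for the product of the laws $\mu_{\beta_k}$. The next lemma is a standard second-moment estimate.

**Lemma 2.2.** Let $\beta$ be a random vector with entries in $[-\frac1{2Q},\frac1{2Q}]$ and mean $\bar\beta$. Suppose its entries split into at most $m$ independent parts, and that $\sum_k(\beta_k-\bar\beta_k)^2\le s$ always holds within each part. If $4Qs\sqrt m\le1$, then
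$$\|\mathbf E\mu_\beta-\mu_{\bar\beta}\|_1\le6Qs\sqrt m .$$

*Proof.* A one-digit law $\mu_\beta$ has density $1+\beta g$ with respect to the uniform law, where $\mathbf Eg=0$ and $\mathbf Eg^2=2Q$. Let $\beta'$ be an independent copy of $\beta$. The $\chi^2$-divergence on one part satisfies
$$1+\chi^2=\mathbf E\prod_k\big(1+c_k(\beta_k-\bar\beta_k)(\beta'_k-\bar\beta_k)\big),\qquad c_k=\mathbf E\frac{g^2}{1+\bar\beta_kg}\le4Q .$$
The product is at most $e^Z$, where $Z=\sum_kc_k(\beta_k-\bar\beta_k)(\beta'_k-\bar\beta_k)$. We have $\mathbf EZ=0$ and $|Z|\le4Qs\le1$. So $1+\chi^2\le1+16Q^2s^2$ on each part.

Multiplying over the parts gives $\chi^2\le e^{16Q^2s^2m}-1\le32Q^2s^2m$. The $L_1$ distance is at most $\sqrt{\chi^2}$. ∎

## 3 From Random Edges to Induced Matchings

The following lemma lets us work with endpoints drawn from very large spaces.

**Lemma 3.1.** Let $\mathcal U,\mathcal V$ be probability spaces and $\mathcal J$ a finite set. For each $J\in\mathcal J$, let $A_J\subseteq\mathcal U$, $B_J\subseteq\mathcal V$ and $f_J:\mathcal U\times\mathcal V\to[0,\Lambda]$ satisfy:

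1. $\mathbf E_Vf_J(U,V)\le1$ for all $U$, and $\mathbf E_Uf_J(U,V)\le1$ for all $V$;
2. $\mathbf Ef_J\ge1/2-\eta$;
3. if $f_J(U,V)>0$, then $(U,V)\in A_{J'}\times B_{J'}$ holds exactly when $J'=J$.

Then for every $n\ge\Lambda/\eta^2$ there is a bipartite $(r,t)$-RS graph with $n$ vertices on each side, $r\ge(1/2-4\eta)n$, and $t\ge\eta|\mathcal J|$.

*Proof.* Sample $U_1,\dots,U_n$ and $V_1,\dots,V_n$ independently, and treat the samples as distinct vertices. For each $J$, give the pair $(U_a,V_b)$ weight $f_J(U_a,V_b)/n$.

Given the sample at a vertex, its total weight has mean at most $1$ and variance at most $\Lambda/n\le\eta^2$. Its expected excess over $1$ is therefore at most $\eta$. Removing all excess leaves a fractional matching of expected value at least $(1/2-3\eta)n$. The graph is bipartite, so its support contains an integral matching $M_J$ that is at least as large.

Since $|M_J|\le n$, for some outcome at least $\eta|\mathcal J|$ of these matchings have size at least $(1/2-4\eta)n$. Shorten them to a common size and take their union. The endpoints of $M_J$ lie in $A_J$ and $B_J$. By condition 3, no edge of another matching joins two of them. Hence the matchings are edge-disjoint and induced. ∎

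## 4 The Construction

### 4.1 Parameters and Names

Let $P_0=1$ and $P_1=Q^2$. For $\ell\ge1$, let
$$P_{\ell+1}=P_\ell^{100},\qquad K_\ell=P_\ell^{32},\qquad D_\ell=36\log_QP_\ell .$$
Thus $D_1=72$ and $Q^{D_\ell}=P_\ell^{36}$. Choose integers $h\ge1$ and $b$ with $\log K_h\le b\le P_{h+1}^{66}$. Set
$$K=K_h,\qquad D=D_{h+1},\qquad N=\varepsilon^{-2}bK^2P_h,\qquad N_d=N/P_d .$$
Then $P_h^{65}\le N\le P_{h+1}^{67}$. The ranges of $N$ for consecutive values of $h$ overlap. So for every large $X$, some choice gives $N\in[X/2,X]$.

Take an ordered tree of height $h$ in which each node of depth $d-1$ has $P_d/P_{d-1}$ children. It has $P_d$ nodes of depth $d$. Identify these nodes, from left to right, with consecutive intervals of length $N_d$ in $[0,N)$.

Fix a Reed–Solomon code over $\mathbb F_{2^b}$ of length $K$ and dimension $\varepsilon K$. Its nonzero words have at least $(1-\varepsilon)K$ nonzero entries. A *name* $J$ assigns to each leaf a $K\times K$ matrix all of whose rows and columns are codewords. These matrices form a space of dimension $(\varepsilon K)^2$, so the set $\mathcal J$ of names has size
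$$|\mathcal J|=2^{\varepsilon^4N}.$$

For a node $c$ of depth $d$, define a word $w^c(J)\in\{\pm1\}^{N_d}$ as follows. For each *position* $(i,j)\in[K]^2$, list the $(i,j)$ entries of all matrices at leaves below $c$, and encode this list with a balanced code. Concatenate the $K^2$ encodings. Every coordinate of the word then belongs to one position, and all positions have equally many coordinates.

### 4.2 Selectors and Weights

For $1\le\ell\le h$, divide $[K]$ into $K_\ell$ equal *scale-$\ell$ intervals*. Arrange these in consecutive *groups* of $P_\ell$ intervals. For $\ell\ge2$, each scale-$(\ell-1)$ interval is a union of such groups. A product of two scale-$\ell$ intervals is a *scale-$\ell$ block*. We also regard a block as the set of coordinates that belong to its positions.

A *scale-$\ell$ factor* is a random vector in $\mathbb R^K$. To sample it, pick one interval uniformly and independently from each group. The vector equals $P_\ell$ on the picked intervals and $0$ elsewhere, so its expectation is the all-ones vector.

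Each node $c$ of depth $d$ has two *selectors*, $x^c$ for rows and $y^c$ for columns. Each is the entrywise product of independent factors of scales $d+1,\dots,h$. All factors are independent, and the selectors of a leaf are all-ones. The entries of any selector average exactly $1$. A product of factors of distinct scales up to $\ell$ has entries at most $P_\ell^2$.

Put $\Gamma_0=\sqrt N/Q$, and $\Gamma_d=\sqrt{NP_d}$ for $d\ge1$. Let $c$ have depth $d$ and parent $u$. For a coordinate $k$ of $c$ at position $(i,j)$, define
$$\alpha_k^+=\frac{\Gamma_d}{N_d}\cdot\frac{x^c_i+y^c_j}{2},\qquad \alpha_k^-=\frac{\Gamma_d}{N_d}\cdot x^u_iy^u_j,\qquad \alpha_k=\alpha_k^+-\alpha_k^- .$$
At the root, set $\alpha^-=0$. Then
$$\sum_k\alpha_k^+=\Gamma_d,\qquad \sum_k|\alpha_k|\le2\Gamma_d,\qquad \sum_k\alpha_k=\begin{cases}\Gamma_0&\text{at the root,}\\0&\text{elsewhere.}\end{cases}$$
Also $|\alpha_k|\le P_h^{11/2}/\sqrt N\le1/(2Q)$.

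### 4.3 Sharing Digits

A node of depth $d$ has $N_d$ counters, one for each coordinate. Digits after the first $D_{d+1}$ in each counter are private to that node. All digits of the root are private. The remaining digits come from two *pools*, numbered $0$ and $1$, each indexed by the integers in $[-4N,2N)$.

Let $u$ be an internal node of depth $e$ with interval $[a,a+N_e)$, and put $d=e+1$. The *region* of $u$ is the segment
$$[2a-4N_e,\ 2a-2N_e)\quad\text{of pool } e\bmod2 .$$
Divide it into $2P_d/P_e$ arrays of $N_d$ digits. For the $p$-th child of $u$, the first $D_{d+1}$ digits of counter $k$ are the $k$-th entries of arrays
$$p,\ p+1,\ \dots,\ p+D_{d+1}-1,$$
in this order. There are enough arrays because $D_{d+1}\le P_d/P_e$.

**Observation 4.1.** If the regions of two distinct nodes intersect, then their depths differ by at least two, and the deeper node lies entirely to the left of the other.

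*Proof.* Regions at the same depth are disjoint, and adjacent depths use different pools. Suppose the deeper node has interval $[a',a'+N_{e'})$ and the other has $[a,a+N_e)$. An intersection implies $2a'-4N_{e'}<2a-2N_e$. Hence $a'+N_{e'}<a-N_e+3N_{e'}\le a$. ∎

### 4.4 The Two Endpoints

Fix a name $J$. When a node $c$ *moves*, each of its counters $k$ undergoes a $(w^c_k(J)\alpha_k)$-move with a fresh coin.

> **The process for $J$.**
> 1. Sample all selectors and coins. Initialize all digits independently and uniformly.
> 2. Move the root.
> 3. Visit the internal nodes in preorder. At each one, move its children from left to right.

The endpoint $U$ is the final value of **all** digits. It contains no selectors or coins. Let $\mathcal U$ be the set of all digit assignments, with the uniform law.

For a node $c$ of depth $d$ and a scale $\ell>d$, call a scale-$\ell$ block *active* if it contains a coordinate with $\alpha_k^++\alpha_k^->0$. The following digits are *known*:

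- all pool digits, and the first $D_1$ digits of each root counter;
- for each node and each active scale-$\ell$ block, the first $D_{\ell+1}$ digits of the counters in that block.

The endpoint $V$ consists of the selectors, the coins, and the **initial** values of the known digits. Its law does not depend on $J$. Let $\mathcal V$ be this probability space.

Every counter with $\alpha_k\ne0$ is known in full. So unknown digits never change. Moreover, given $V$ and any name $J'$, one can *replay* the process for $J'$ on the known digits.

**Claim 4.2.** At most $85N$ digits are known.

*Proof.* The first item contributes $12N+72N$ digits. For $\ell>d$, each of $x^c,y^c,x^u$ is supported on at most a $1/P_\ell$ fraction of the scale-$\ell$ intervals. So at most a $3/P_\ell$ fraction of the blocks are active. Each depth has $N$ counters in total. The second item therefore contributes at most $N\sum_{\ell\ge1}3\ell D_{\ell+1}/P_\ell\le N$ digits. ∎

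### 4.5 The Tests

Fix a name $J'$ and a node $c$ of depth $d$, and write $w'=w^c(J')$. Let $z_k$ be the counters of $c$ in $U$. Let $\tilde z_k$ be these counters just before $c$ moves in $V$'s replay for $J'$. Let $s_k$ be the number of known digits of counter $k$. Define the *scores*
$$S_U^c(J')=\sum_kw'_k\langle z_k\rangle,\qquad S_V^c(J')=\sum_kw'_k\langle\tilde z_k\rangle_{s_k}.$$
We say that $U$ is *regular for $J'$ at $c$* if, for every $d<\ell\le h$,
$$\sum_{\text{scale-}\ell\text{ blocks }R}\ \Big|\sum_{k\in R}w'_k\big(\langle z_k\rangle-\langle z_k\rangle_{D_\ell}\big)\Big|\le\frac{\sqrt{N_d}}{P_\ell}.\tag{1}$$

Each name $J'$ has a phase $\theta_{J'}\in[0,2)$, chosen later.

The set $A_{J'}$ consists of all $U$ such that:

- $U$ is regular for $J'$ at every node;
- $|S_U^c(J')|\le6\varepsilon\Gamma_d$ at every non-root node $c$, where $d$ is its depth;
- $\theta_{J'}+S_U^{\rm root}(J')/\Gamma_0\in[1+15\varepsilon,\,2-15\varepsilon]$ modulo $2$.

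The set $B_{J'}$ consists of all $V$ such that:

- $|S_V^c(J')|\le\varepsilon\Gamma_d$ at every non-root node $c$, where $d$ is its depth;
- $\theta_{J'}+S_V^{\rm root}(J')/\Gamma_0\in[20\varepsilon,\,1-20\varepsilon]$ modulo $2$.

## 5 Analysis of the Construction

Fix the true name $J$. Call a node $c$ of depth $d$ *good* if the following hold.

- **(G1)** Either $c$ is the root, or $|S_V^c(J)|\le\varepsilon\Gamma_d$.
- **(G2)** $U$ is regular for $J$ at $c$.
- **(G3)** The counters that are not central just before $c$ moves have $\sum|\alpha_k|\le\varepsilon\Gamma_d$.
- **(G4)** For each $s\le D_{d+1}$, the move of $c$ changes the values $\langle\cdot\rangle_s$ of its counters by at most $3\Gamma_d$ in total absolute value.

Condition (G2) involves only private digits. So goodness is determined by the selectors and the counters of $c$ just before and just after its move.

Let $\mathcal G$ be the event that all nodes are good. The following lemma says that $U$ hides the name. We prove it in Section 5.4.

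**Lemma 5.1.** $\displaystyle\sum_{U_0\in\mathcal U}\Big|\Pr[U=U_0\text{ and }\mathcal G]-\frac1{|\mathcal U|}\Big|\le\varepsilon$. In particular, $\Pr[\mathcal G]\ge1-\varepsilon$.

### 5.1 Comparing the Two Scores

**Lemma 5.2.** Assume $\mathcal G$, and let $c$ have depth $d$. Suppose that $J'$ agrees with $J$ on every leaf to the left of $c$, and that $U$ is regular for $J'$ at $c$. With $w=w^c(J)$ and $w'=w^c(J')$,
$$\Big|S_U^c(J')-S_V^c(J')-\sum_kw'_kw_k\alpha_k\Big|\le5\varepsilon\Gamma_d .$$

*Proof.* We first show that the replay is correct at $c$. By Observation 4.1, every earlier move on a digit of $c$ is made by a node lying to the left of $c$. Such a node is either an earlier sibling or a child of a deeper node with an overlapping region. By induction on time, the counters of $c$ before its move depend only on the matrices to the left of $c$. So the replay for $J'$ reproduces their known digits.

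We now bound five errors, each by $\varepsilon\Gamma_d$.

*Unknown digits.* Consider a counter that is not fully known, and let $\ell>d$ be the first scale at which its block is inactive. Exactly $D_\ell$ of its digits are known, and the rest appear unchanged in $U$. The counters with a given $\ell$ form a union of scale-$\ell$ blocks. By (1), restoring the unknown digits changes $S_V^c(J')$ by at most
$$\sum_{\ell>d}\sqrt{N_d}/P_\ell\le2\sqrt{N_d}/Q^2\le\varepsilon\Gamma_d .$$

*Non-central counters and rounding.* By Lemma 2.1(1), the move of $c$ changes the inner product with $w'$ by $\sum_kw'_kw_k\alpha_k$, up to two errors. Non-central counters contribute at most $\varepsilon\Gamma_d$, by (G3). Rounding contributes at most $N_dQ^{-D}$. This is at most $\varepsilon\Gamma_d$, because $\Gamma_d/N_d\ge1/(Q\sqrt N)\ge P_{h+1}^{-34}$ and $Q^{-D}=P_{h+1}^{-36}$.

*Later siblings.* Consider the sibling $j$ places after $c$. It shares digits with $c$ only if $j<D_{d+1}$. In that case, its first $D_{d+1}-j$ digits are digits $j+1,\dots,D_{d+1}$ of the corresponding counter of $c$. By (G4), its move changes the counters of $c$ by at most $3\Gamma_dQ^{-j}$ in total. The sum over $j\ge1$ is at most $\varepsilon\Gamma_d$.

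*Other later moves.* By Observation 4.1, any other later move on a digit of $c$ is made by a node of depth $e$ with $1\le e\le d-2$. By (G4) with $s=D_{e+1}$, such a node changes the pool digits of at most $3\Gamma_eQ^{D_{e+1}}$ counters. All these nodes together therefore change at most
$$\sum_{e=1}^{d-2}P_e\cdot D_{e+1}\cdot3\Gamma_eP_{e+1}^{36}\le\sqrt N\,P_{d-1}^{37}\le\varepsilon\Gamma_d$$
digits, where we used $\Gamma_d=\sqrt N\,P_{d-1}^{50}$. Each changed digit alters the score of $c$ by less than $1$. ∎

### 5.2 Only the True Name Passes

**Lemma 5.3.** Assume $\mathcal G$. If $V\in B_J$, then $U\in A_J$.

*Proof.* Regularity is (G2). Apply Lemma 5.2 with $J'=J$. At a non-root node, $\sum_k\alpha_k=0$, so (G1) gives $|S_U^c(J)|\le6\varepsilon\Gamma_d$. At the root, the difference of the scores divided by $\Gamma_0$ is within $5\varepsilon$ of $1$. This takes the interval defining $B_J$ into the interval defining $A_J$. ∎

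**Lemma 5.4.** Assume $\mathcal G$. For any choice of phases, no name $J'\ne J$ has both $U\in A_{J'}$ and $V\in B_{J'}$.

*Proof.* Suppose $J'$ does. Consider the leftmost leaf at which $J'$ and $J$ differ. Lemma 5.2 applies at this leaf and at all its ancestors.

Call a position *wrong for $c$* if the two names differ there at some leaf below $c$. Call a row or column wrong for $c$ if it contains such a position. Define
$$\rho(c)=\frac1K\sum_{i\text{ wrong row}}x^c_i,\qquad \kappa(c)=\frac1K\sum_{j\text{ wrong column}}y^c_j,\qquad \sigma(c)=\frac{\rho(c)+\kappa(c)}2\in[0,1].$$
We show that $\sigma(c)\ge1-20\varepsilon$ along the path from this leaf to the root.

At the leaf, the difference of the two matrices has a nonzero row and a nonzero column, and both are codewords. Its selectors are all-ones, so $\sigma\ge1-\varepsilon$.

Now let $c$ be on the path, with depth $d$. Let $\Delta^\pm$ be the sum of $\alpha_k^\pm/\Gamma_d$ over the coordinates where $w^c(J')$ and $w^c(J)$ disagree. A wrong row or column contains at least $(1-\varepsilon)K$ wrong positions. At each wrong position, the words disagree in a $\frac12\pm\varepsilon$ fraction of the coordinates. Hence
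$$\frac{\sigma(c)}2-2\varepsilon\ \le\ (\tfrac12-\varepsilon)(1-\varepsilon)\sigma(c)\ \le\ \Delta^+\ \le\ \frac12+\varepsilon.\tag{2}$$

Suppose $c$ has a parent $u$. Every position that is wrong for $c$ lies in a row and a column that are wrong for $u$. Therefore
$$\Delta^-\le(\tfrac12+\varepsilon)\rho(u)\kappa(u)\le\frac{\sigma(u)^2}2+\varepsilon.\tag{3}$$
Since $\sum_k\alpha_k=0$, we have $\sum_kw'_kw_k\alpha_k=-2\Gamma_d(\Delta^+-\Delta^-)$. The tests and Lemma 5.2 bound its absolute value by $(6+1+5)\varepsilon\Gamma_d$. So $\Delta^+-\Delta^-\le6\varepsilon$. With (2) and (3), this gives
$$\sigma(u)^2\ge\sigma(c)-18\varepsilon\ge1-38\varepsilon\ge(1-20\varepsilon)^2,$$
where the last step uses $\varepsilon\le1/200$. This completes the induction.

At the root, (2) now gives
$$\frac1{\Gamma_0}\sum_kw'_kw_k\alpha_k=1-2\Delta^+\in[-2\varepsilon,24\varepsilon].$$
By Lemma 5.2, the two root scores differ by at most $29\varepsilon\Gamma_0$. But the intervals defining $A_{J'}$ and $B_{J'}$ are at distance $35\varepsilon$ modulo $2$, a contradiction. ∎

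### 5.3 Proof of Theorem 1

The event $\mathcal G$ does not depend on the phases. Given $\mathcal G$, a uniformly random phase puts $V$ in $B_J$ with probability $1/2-20\varepsilon$. By Lemma 5.1, we can therefore fix $\theta_J$ so that the event
$$\mathcal E=\mathcal G\cap\{V\in B_J\}$$
has probability at least $1/2-21\varepsilon$. Define
$$p_J(U_0)=|\mathcal U|\cdot\Pr[U=U_0,\ \mathcal E],\qquad f_J(U_0,V_0)=\frac{|\mathcal U|\cdot\Pr[U=U_0,\ \mathcal E\mid V=V_0]}{\max\{1,p_J(U_0)\}} .$$

We check the hypotheses of Lemma 3.1.

- Condition 1 is immediate from the definition.
- By Lemma 5.1, the denominator removes mass at most $\varepsilon$. So condition 2 holds with $\eta=22\varepsilon$.
- Condition 3 follows from Lemmas 5.3 and 5.4.
- Given $V$, the unknown digits are uniform and appear unchanged in $U$. So Claim 4.2 gives $f_J\le\Lambda:=Q^{85N}$.

Let $\varepsilon$ be the largest power of $1/2$ that is at most $\min\{\gamma/88,2^{-8}\}$. For large $n$, choose $N\in[X/2,X]$ with $X=(\log n)/(86\log Q)$. Then $n\ge\Lambda/\eta^2$. Lemma 3.1 gives $r\ge(1/2-\gamma)n$ and
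$$t\ge\varepsilon\,2^{\varepsilon^4N}\ge\varepsilon\, n^{\varepsilon^4/(516\log(1/\varepsilon))}.\qquad∎$$

### 5.4 Proof of Lemma 5.1

List the internal nodes in preorder as $u_1,\dots,u_M$. Step $0$ is the move of the root, and step $m\ge1$ consists of the moves of the children of $u_m$. After step $m$, call $u_1,\dots,u_m$ *finished*. The selectors of finished nodes are not used again.

**The ideal laws.** Let $\bar\alpha$ be obtained from $\alpha$ by replacing the selectors of finished nodes with all-ones vectors. A non-root node that has moved has $\bar\alpha=0$ if it is finished or is a leaf. Call the remaining non-root nodes that have moved *pending*.

We define a law $I_m$ on the digits and the selectors of unfinished nodes. The selectors have their original law. Given them, all digits are independent. The first digit of counter $k$ of the root or of a pending node $c$ has law $\mu_{w^c_k(J)\bar\alpha_k}$. All other digits are uniform.

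The parent of every pending node is a proper ancestor of $u_{m+1}$. By Observation 4.1, the regions of $u_{m+1}$ and of its ancestors are pairwise disjoint. Thus the first digits just specified are distinct, and none lies in the region of $u_{m+1}$.

**One step from an ideal law.** By Lemma 2.1(2), step $0$ produces exactly $I_0$. Now run step $m$ from $I_{m-1}$, and write $u=u_m$. Condition on the selectors that remain.

The counters of the first child are independent and uniform. Its move leaves all digits but the first uniform, and later siblings do not use those first digits. Repeating this argument shows two things.

- Every child has independent uniform counters just before it moves.
- After the step, the digits are still independent, and the children's first digits have the laws $\mu_{w_k\alpha_k}$.

To reach $I_m$, it remains to average over $x^u$ and $y^u$.

Let $e$ be the depth of $u$. Replace the factors of its selectors by their means one at a time, in decreasing order of scale. Consider a row factor of scale $\ell\ge e+1$; columns are symmetric. Condition on all other factors that remain.

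This factor affects only the first digits of $u$ and its children. Their parameters are affine functions of it. They split into at most $K_\ell$ independent parts, one for each group of rows, and each part holds a $P_\ell/K_\ell$ fraction of the coordinates.

All factors of $u$ at larger scales have already been replaced. So a parameter at depth $d\in\{e,e+1\}$ differs from its mean by at most $P_\ell^4\Gamma_d/N_d$. Since $\Gamma_d^2/N_d\le P_d^2$, Lemma 2.2 applies with
$$s=\frac{P_\ell}{K_\ell}\cdot P_\ell^8\cdot\big(P_e^2+P_{e+1}^3\big)\le\frac{2P_\ell^{12}}{K_\ell}.$$
The replacement changes the law by at most $12QP_\ell^{-4}$ in $L_1$.

At most $P_\ell$ nodes have depth less than $\ell$. So all replacements, over all steps, cost at most
$$\sum_{\ell\ge1}24QP_\ell^{-3}\le\varepsilon/4 .$$

**Bad nodes.** We bound the probability that a node of depth $d$ is not good when its counters start independent and uniform, given the selectors.

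*(G1).* The score has mean zero and variance at most $N_d$. By Chebyshev's inequality, a non-root node fails with probability at most $1/(\varepsilon^2P_d^2)$.

*(G2).* The digits appearing in (1) are uniform after the move. Each of the $K_\ell^2$ block sums has standard deviation at most $Q^{-D_\ell}\sqrt{N_d}/K_\ell$. So the left side of (1) has mean at most $P_\ell^{-4}\sqrt{N_d}$. By Markov's inequality, it fails at scale $\ell$ with probability at most $P_\ell^{-3}$.

*(G3) and (G4).* Each condition concerns a sum of independent variables in $[0,1]$, whose variance is at most its mean. For (G3), the mean is at most $8\Gamma_d/Q\le\varepsilon\Gamma_d/2$. For each $s$ in (G4), it is at most $2\Gamma_d$, by Lemma 2.1(3). Chebyshev's inequality bounds the total failure probability by $(2/\varepsilon+2D)/\Gamma_d$. This is at most $P_h^{-30}$, because $\Gamma_d\ge P_h^{32}$ and $D\le P_h$.

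Summed over all nodes, these probabilities are at most
$$\frac{2}{\varepsilon^2P_1}+\frac2{P_1^2}+\frac{2}{P_h^{29}}\le\frac\varepsilon4 .$$

**Combining the steps.** Let $\nu_m$ be the true law of the digits and unfinished selectors after step $m$, restricted to the event that all nodes moved so far are good.

Performing a step, discarding its bad outcomes, and forgetting selectors cannot increase $L_1$ distance. Hence $\|\nu_m-I_m\|_1$ exceeds $\|\nu_{m-1}-I_{m-1}\|_1$ by at most the averaging error of step $m$ plus its failure probability under $I_{m-1}$. Including step $0$, we obtain
$$\|\nu_M-I_M\|_1\le\varepsilon/2 .$$

Under $I_M$ no node is pending. Only the first digits of the root are non-uniform, with parameters $\pm\Gamma_0/N$. The $\chi^2$-divergence of $I_M$ from the uniform law is therefore
$$\big(1+2Q\Gamma_0^2/N^2\big)^N-1\le e^{2/Q}-1\le4/Q .$$
Its $L_1$ distance from uniform is at most $2/\sqrt Q\le\varepsilon/2$. The triangle inequality finishes the proof. ∎

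## 6 Lower Bounds for Streaming Matching

### 6.1 Adversarial Order

*Proof of Theorem 2.* We follow the reduction of [GKK12]. Assume $\gamma\le1/3$ and put $\lambda=\gamma/6$. Take the graph of Theorem 1 with $n$ vertices on each side, and shorten its matchings $M_1,\dots,M_t$ to size $r=\lceil(1/2-\lambda)n\rceil$.

The first part of the stream contains each edge independently with probability $1-\lambda$. Let $X_j$ record which edges of $M_j$ are present. Next choose $j\in[t]$ uniformly. The second part of the stream joins each vertex outside $M_j$ to a new vertex of its own. There are at most $4n$ vertices in all.

With probability $1-o(1)$, the input has a matching of size
$$2(n-r)+(1-2\lambda)r\ge(3/2-\lambda)n .$$
Since $M_j$ is induced, any matching has at most $2(n-r)\le(1+2\lambda)n$ edges outside $M_j$. A $(2/3+\gamma)$-approximation must therefore contain at least $\gamma n$ edges of $M_j$.

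By averaging, fix the algorithm's random bits. Let $\Pi$ be its memory after the first part, so that its output is a function of $(\Pi,j)$. With probability at least $1/2$, the output contains at least $\gamma n$ edges of $M_j$ and all of them are present. If $X_j$ were replaced by an independent copy, this event would have probability at most $(1-\lambda)^{\gamma n}$. Data processing for relative entropy gives
$$\mathbb I(X_j;\Pi\mid j)\ge\lambda\gamma n/2-1 .$$
The variables $X_1,\dots,X_t$ are independent, so the left side is at most $\mathbb H(\Pi)/t$. The algorithm thus needs $\Omega(\gamma^2nt)=\Omega(n^{1+\delta})$ bits. ∎

### 6.2 Random Order

*Proof of Corollary 3.* The lower bound in [AB21, Section 5] starts from a bipartite $(m/3,t)$-RS graph with $m$ vertices on each side. From it, that proof builds random-order instances on $n=\Theta(m\log m)$ vertices. On these instances, $o(mt)$ bits do not suffice for a $(1-\varepsilon)$-approximation, for some $\varepsilon=\Theta(1/\log m)$. Theorem 1 with $\gamma=1/6$ supplies $t=m^{\Omega(1)}$, and hence $mt=n^{1+\Omega(1)}$. ∎
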